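# Motivic classes of classifying stacks of projective linear groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Over a field of characteristic zero, we show that the class of $B\mathrm{PGL}_n$ in the Grothendieck ring of stacks differs from the inverse of the class of $\mathrm{PGL}_n$ whenever $n$ is divisible by $8$ or by the square of an odd prime. For such $n$, the class is not even a rational function of the class of the affine line. The obstruction comes from the second Morava $K$-theory, and it vanishes for all other $n$.

## Introduction

Let $k$ be a field and let $\mathbb L$ be the class of the affine line. The Grothendieck ring of stacks $\mathrm K_0(\mathrm{Stack}_k)$ is obtained from the Grothendieck ring of varieties by inverting $\mathbb L$ and all $\mathbb L^m-1$ [Ek1]. In this ring, a special group $G$ satisfies
$$\{BG\}=\{G\}^{-1},$$
and one may ask which other connected groups do.

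Bergh [Be1] proved the formula for $\mathrm{PGL}_n$ with $n=2,3$, provided that $n!$ is invertible in $k$ and $k$ contains the $n$-th roots of unity. It is also known for the split special orthogonal groups [DY, TV], and for $G_2$, $\mathrm{Spin}_7$ and $\mathrm{Spin}_8$ [PiT]. Pirisi and Talpo expect it to fail for large spin groups, and Scavia [Sc1] found a non-split torus for which it fails. Our main result is that Bergh's formula fails for a set of integers $n$ of positive density, even over $\mathbb C$.

**Theorem A.** *Let $k$ be a field of characteristic zero, and let $n$ be divisible by $8$ or by the square of an odd prime. Then $\{B\mathrm{PGL}_n\}\neq\{\mathrm{PGL}_n\}^{-1}$ in $\mathrm K_0(\mathrm{Stack}_k)$. In fact, there is no non-zero $f\in\mathbb Z[\mathbb L]$ with $f\cdot\{B\mathrm{PGL}_n\}\in\mathbb Z[\mathbb L]$.*

Ekedahl [Ek1, Ek2] used torsion in integral cohomology to distinguish classes of stacks (see also [Sc2]). We use a variant of his invariants. For each prime $p$, we construct an additive map
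$$\Phi_p\colon \mathrm K_0(\mathrm{Stack}_{\mathbb C})\to\mathbb Q(q),\qquad \Phi_p(\mathbb Lx)=q\,\Phi_p(x),\qquad \Phi_p(1)=0,$$
which counts the odd-degree classes in the second Morava $K$-theory of a smooth projective variety. Put $d_2=8$, and $d_p=p^2$ for odd $p$.

**Theorem B.** *The rational function $\Phi_p(B\mathrm{PGL}_n)$ is non-zero if and only if $d_p$ divides $n$. In that case, its order at $q=1$ is exactly $1-n/d_p$.*

The proof does not compute the class. We first split it according to the index of the universal Azumaya algebra, which isolates the case $n=d_p$. We then express the value of $\Phi_p$ at $q=1$ as a signed sum of contributions from centralisers of abelian subgroups. Only one conjugacy class of centralisers in $\mathrm{PGL}_{d_p}$ contributes, so there is no cancellation.

We do not prove the converse of Theorem A. For $n=m$, $2m$ or $4m$, with $m$ odd and squarefree, Theorem B says only that all our obstructions vanish.

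**Outline.** Section 1 contains preliminaries and the definition of $\Phi_p$. The decomposition by the index is given in Section 2. In Sections 3 and 4, we compare $\Phi_p$ with the Morava $K$-theory of Deligne–Mumford stacks and of classifying stacks. Sections 5 and 6 treat the groups of monomial matrices that we need. The theorems are proved in Section 7.

## 1. Preliminaries

Except in the proof of Theorem A, we work over $\mathbb C$. Stacks are of finite type with affine stabilisers, and reductive groups may be disconnected. We fix a prime $p$. For a finite abelian group $A$, we write $A^\vee$ for its character group and $|A|_p$ for the order of its Sylow $p$-subgroup. Put $\Lambda=\mathbb Z[\mathbb L^{\pm1},(\mathbb L^m-1)^{-1}: m\ge1]$.

### 1.1. Classes of stacks

We write $R(\mathcal S)$ for the Grothendieck ring of stacks over a stack $\mathcal S$, and $\int_{\mathcal S}$ for the push-forward to the point. We use the basic properties in [Be1, §2] freely. In particular, $R(\mathcal S)$ is spanned over $\Lambda$ by varieties over $\mathcal S$, and classes are multiplicative in fibrations with special structure group.

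**Lemma 1.1.** *Let $G$ act on $\mathbb A^\Omega$ by monomial matrices, with orbits of lengths $w_1,\dots,w_s$ on $\Omega$. Then*
$$\{[\mathbb G_m^\Omega/G]\}-\prod_i(\mathbb L^{w_i}-1)\,\{BG\}$$
*is a $\Lambda$-linear combination of classes $\{BG'\}$, where $G'\subsetneq G$ contains the kernel of the action on $\Omega$.*

*Proof.* Stratifying by supports gives $\mathbb L^{|\Omega|}\{BG\}=\sum_J\{[\mathbb G_m^J/G_J]\}$. Here $J$ runs over the subsets of $\Omega$ modulo $G$, and $G_J$ is the stabiliser of $J$. Now use induction on $|\Omega|$. ∎

### 1.2. Even groups

Let $K$ be the second Morava $K$-theory at $p$, so that $K^*=\mathbb F_p[v^{\pm1}]$ with $v$ of degree $-(2p^2-2)$. The cohomology of a quotient stack $\mathcal X$ is that of its Borel construction. We put
$$\operatorname{odd}(\mathcal X)=\dim_{K^*}K^{\mathrm{odd}}(\mathcal X)$$
and call $\mathcal X$ *even* if this number is zero. A group $G$ is *even* if $BG$ is even.

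We recall some standard facts (see for instance [HKR]).

- The theory $K$ is complex oriented. Its cohomology is dual to its homology, and is therefore the limit over finite subcomplexes.
- If $A$ is a finite subgroup of a torus $S$, then $K^*(BS)\to K^*(BA)$ is surjective, and the target has dimension $|A|_p^2$.
- By the transfer, a reductive group $G$ is even if it has an even reductive subgroup $H$ such that $\chi(G/H)$ is prime to $p$.

The next statement is the Atiyah–Bott lemma. For its use in Morava $K$-theory, compare [PoT].

**Lemma 1.2.** *Suppose that a central cocharacter of $G$ acts trivially on a $G$-variety $Z$, and with non-zero weights on an equivariant vector bundle $N$. Then the Euler class of $N$ acts injectively on $K^*([Z/G])$.*

*Proof.* We may assume that $[Z/G]$ is connected. Pull back along the action map $B\mathbb G_m\times[Z/G]\to[Z/G]$, which has a section. Then restrict to $B\mathbb G_m\times Z_0$, for a finite connected subcomplex $Z_0$. On the graded pieces of the skeletal filtration of $K^*(Z_0)[[x]]$, the Euler class acts as $\prod_i[w_i](x)$, where the $w_i$ are the weights. This power series is non-zero, so it acts injectively. ∎

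Suppose that a smooth closed substack $\mathcal Z$ of a smooth stack $\mathcal X$ has a normal bundle of this kind, up to homotopy equivalence. The Gysin sequence then breaks into short exact sequences, so
$$\mathcal X\text{ is even}\iff \mathcal Z\text{ and }\mathcal X\setminus\mathcal Z\text{ are even}.\tag{1.1}$$

**Lemma 1.3.**

(a) *If $G=G_1S$, where $S$ is a central torus, then $G$ is even if and only if $G_1$ is even.*

(b) *Let an even group $G$ act monomially on $\mathbb A^\Omega$. Assume that $G^0$ is a torus which surjects onto $\mathbb G_m^\Omega$. Then the stabiliser of $(1,\dots,1)$ is even.*

*Proof.* (a) By induction, we may assume that $G/G_1=\mathbb G_m$. Let $c$ be the Euler class of this character. Lemma 1.2 gives $K^*(BG_1)=K^*(BG)/c$, which proves one implication. If $G_1$ is even, then every odd class on $BG$ is infinitely divisible by $c$. It therefore vanishes on all finite subcomplexes, and is zero.

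(b) Consider a stratum $[\mathbb G_m^J/G_J]$ as in Lemma 1.1. By averaging, a multiple of the cocharacter which scales the coordinates outside $J$ lifts to a central cocharacter of $G_J$. Hence we may remove the closed strata one at a time using (1.1). ∎

We call a group *elementary* if it has a diagonalisable normal subgroup whose quotient is a cyclic $p$-group. Closed subgroups of elementary groups are elementary. Finite cases of the following result go back to Tezuka–Yagita and Kriz (see [Kr]).

**Proposition 1.4.** *Elementary groups are even.*

*Proof.* Let $D\subset G$ be the diagonalisable subgroup, and let $g$ lift a generator of $\Gamma=G/D$. Embed $D^\Gamma$ in a torus $S$, and replace $G$ by $(G\times S)/D^\Gamma$ using Lemma 1.3(a). Now $g^{|\Gamma|}$ has a central $|\Gamma|$-th root, so we may assume that $G=D\rtimes\Gamma$.

Suppose first that $D=\mathbb G_m^\Omega$ for a $\Gamma$-set $\Omega$. Then $BG$ is the colimit of the stacks $[(\mathbb P^N)^\Omega/\Gamma]$. These are stratified by vector bundles over classifying stacks of subgroups of $\Gamma$, so they are even.

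In general, take a coflasque resolution $0\to\hat Q\to\hat P\to\hat D\to0$ of the character module, with $\hat P$ a permutation lattice. Since $\Gamma$ is cyclic, the theorem of Endo and Miyata shows that $\hat Q$ is a summand of a permutation lattice (see [CS, §1]). Since $\Gamma$ is a $p$-group, $\hat Q\otimes\mathbb Z_p$ is then a permutation module. Thus $\hat Q$ contains a permutation lattice of finite index prime to $p$. Replacing $\hat Q$ by this sublattice does not change the mod $p$ homology of $BD$. We conclude by applying Lemma 1.3(b) to the action of $P\rtimes\Gamma$ on the torus $Q$. ∎

### 1.3. Lubin–Tate theory

Let $E$ be the Lubin–Tate theory of height $2$ over $\overline{\mathbb F}_p$. The ring $E^0=W(\overline{\mathbb F}_p)[[u_1]]$ is regular local of dimension $2$. All $E$-modules are understood to be $K$-local. We write $E[X]$ and $E^X$ for the chains and cochains on a space $X$. In Sections 5 and 6, we use the following results.

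- **(E1)** A finite group $G$ is even if and only if $E^*(BG)$ is finite free and concentrated in even degrees [HS, §8]. An element of $E^0(BG)$ is then determined by its pull-backs along all homomorphisms $(\mathbb Z/p^N)^2\to G$, for any sufficiently large $N$ [HKR, Theorem C].
- **(E2)** For a finite group acting on an $E$-module, homotopy orbits and homotopy fixed points agree [HL, §5.2].
- **(E3)** For a finite abelian $p$-group $M$, there are natural equivalences of commutative $E$-algebras $E[BM]\simeq E^{BM^\vee}$ and $E[M]\simeq E^{B^2M^\vee}$ [HL, Corollary 5.3.26]. See also [BCSY].
- **(E4)** For such $M$, taking global sections is an equivalence from local systems of $E$-modules on $B^2M$ to $E^{B^2M}$-modules [HL, §5.4], [BCSY, Theorem B].

### 1.4. The invariant

Let $\kappa$ be the connective cover of $K$. For a smooth projective variety $X$, the graded $\mathbb F_p[v]$-module $\kappa^*(X)$ is a finite sum of cyclic modules. Let $b_i(X)$ be the number of free summands generated in degree $i$, and put
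$$\Phi(X)=\Phi_p(X)=\sum_i b_{2i+1}(X)\,q^i .$$
This polynomial has non-negative coefficients, and its value at $1$ is $\operatorname{odd}(X)$.

The blow-up and projective bundle formulas hold in the complex oriented theory $\kappa$. By Bittner's presentation [Bi], $\Phi$ therefore extends to an additive map $\mathrm K_0(\mathrm{Var}_{\mathbb C})\to\mathbb Z[q]$ with $\Phi(\mathbb Lx)=q\Phi(x)$. Localising gives a $\Lambda$-linear map $\mathrm K_0(\mathrm{Stack}_{\mathbb C})\to\mathbb Q(q)$ which vanishes on $\Lambda$. When $\Phi(x)$ is regular at $q=1$, we denote its value there by $\varphi(x)$.

## 2. Decomposing by the index

Let $\mathcal A$ be an Azumaya algebra of degree $n$ on a stack $\mathcal S$. For $d\mid n$, let $J_d\subset R(\mathcal S)$ be spanned by the stacks on which the index of $\mathcal A$ divides $d$ at every field-valued point. These are ideals, with $J_dJ_e\subset J_{\gcd(d,e)}$ and $J_n=R(\mathcal S)$. Let $J_{<d}$ be the sum of the $J_e$ over the proper divisors $e$ of $d$.

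Let $X_d\to\mathcal S$ be the generalised Severi–Brauer scheme of right ideals of reduced dimension $d$. Its class lies in $J_d$. Writing $[m]_x=1+x+\dots+x^{m-1}$, we define recursively
$$\eta_d=\Big(1-\sum_{e\mid d,\ e<d}\eta_e\Big)\frac{\{X_d\}}{[n/d]_{\mathbb L^{d^2}}}\in R(\mathcal S).\tag{2.1}$$

**Lemma 2.1.** *The $\eta_d$ are orthogonal idempotents, and $J_d=\bigoplus_{e\mid d}\eta_eR(\mathcal S)$. In particular, $\sum_{d\mid n}\eta_d=1$ and $\eta_dJ_{<d}=0$.*

*Proof.* Put $m=n/d$ and $x=\mathbb L^{d^2}$. By Wedderburn's theorem and noetherian induction, $J_d$ is spanned by varieties $T$ on which $\mathcal A\cong M_m(\mathcal D)$, with $\mathcal D$ of degree $d$.

Over such a $T$, take the Białynicki-Birula decomposition of $X_d$ for a generic cocharacter of the diagonal torus $\mathbb G_m^m$. The fixed components are products of generalised Severi–Brauer schemes of $\mathcal D$, indexed by the decompositions $d=d_1+\dots+d_m$. If $0<d_i<d$ for some $i$, the corresponding cell lies in $J_{<d}$. The remaining cells are vector bundles over $T$ of ranks $0,d^2,\dots,(m-1)d^2$. Hence
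$$\{X_d\}\,y\equiv[m]_x\,y\pmod{J_{<d}}\qquad\text{for all }y\in J_d .$$

By induction, $\epsilon=\sum_{e\mid d,\,e<d}\eta_e$ is a unit element for $J_{<d}$. The congruence gives $\eta_dy=(1-\epsilon)y$ for $y\in J_d$. Since $\eta_d\in J_d$, it follows that $\eta_d$ is idempotent and that $J_d=J_{<d}\oplus\eta_dR(\mathcal S)$. Finally, for any divisor $e<d$ of $n$, we have $\eta_e\eta_d\in J_{<d}$. Hence $\eta_e\eta_d=\eta_e\eta_d^2=0$. ∎

By (2.1), the $\eta_d$ are compatible with pull-back. By the lemma, $\eta_d$ is determined by $J_d$ and $J_{<d}$. So it is unchanged if $\mathcal A$ is replaced by a Brauer equivalent algebra of degree divisible by $d$. We put
$$\nu_d=\int_{B\mathrm{PGL}_d}\eta_d,\qquad g_m(x)=\prod_{i=0}^{m-1}(x^m-x^i).$$

**Proposition 2.2.** *For every $n$, we have*
$$\{B\mathrm{PGL}_n\}=\sum_{d\mid n}\frac{\mathbb L^{d^2}-1}{g_{n/d}(\mathbb L^{d^2})}\,\nu_d .$$

*Proof.* Fix $d$, and keep the notation $m$ and $x$. Let $I_j$ be the integral of $\eta_d$ over the classifying stack of $L_j=(\mathrm{GL}_d\times\mathrm{GL}_{jd})/\mathbb G_m$. Thus $I_0=\nu_d$.

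Stratify the representation $\operatorname{Hom}(\mathbb C^d,\mathbb C^{jd})$ of $L_j$ by rank. The strata of rank strictly between $0$ and $d$ lie in $J_{<d}$. The injective maps form one orbit, with stabiliser $\mathbb G_a^{(j-1)d^2}\rtimes L_{j-1}$. Therefore $x^jI_j=I_j+x^{-(j-1)}I_{j-1}$, and so $I_j=\nu_d/g_j(x)$.

Over $B\mathrm{PGL}_n$, the stack $X_d$ is the classifying stack of the parabolic subgroup $\mathbb G_a^{(m-1)d^2}\rtimes L_{m-1}$. Since $\{X_d\}\eta_d=[m]_x\eta_d$, we get
$$[m]_x\int_{B\mathrm{PGL}_n}\eta_d=x^{-(m-1)}I_{m-1}.$$
The integral is thus $(x-1)\nu_d/g_m(x)$. Summing over $d$ gives the result. ∎

## 3. Split stacks

In this section, we compare $\Phi$ with Morava $K$-theory for a class of Deligne–Mumford stacks.

**Definition.** A *split stack* is a smooth proper Deligne–Mumford stack with projective coarse space, of the form $\mathcal Y=[Z/S]$ with $S$ a torus.

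Such a presentation amounts to a finite family of line bundles on which all stabilisers act jointly faithfully. Split stacks are therefore stable under blowing up smooth centres and taking roots of smooth divisors. The map from $Z$ to the coarse space is affine.

For a finite subgroup $A\subset S$, the fixed locus $\mathcal Y^A=[Z^A/S]$ is again split. The *strata* of $\mathcal Y$ are the connected components of the loci of constant stabiliser. We write $A_{\mathcal U}$ for the stabiliser along a stratum $\mathcal U$. Each connected component of $\mathcal Y^A$ is a union of strata, exactly one of which is open in it, and every stratum arises in this way.

The tori $S$ and $S/A_{\mathcal U}$ have the same class, so $\mathcal U$ has the same class as its coarse space. In particular, $\Phi(\mathcal U)$ and $\Phi(\mathcal Y)$ are polynomials.

The following formula is modelled on the formula for Euler characteristics in [HKR].

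**Proposition 3.1.** *For a split stack $\mathcal Y$, we have*
$$\operatorname{odd}(\mathcal Y)=\sum_{\mathcal U}|A_{\mathcal U}|_p^2\,\varphi(\mathcal U),$$
*where $\mathcal U$ runs over the strata.*

*Proof.* We use induction on the dimension, and assume that $\mathcal Y$ is connected. Let $A$ be the generic stabiliser. Replacing $S$ by $S/A$ divides both sides by $|A|_p^2$; for the left-hand side, this is the Leray–Hirsch theorem. So we may assume that $A$ is trivial.

Let $\mathcal Y'\to\mathcal Y$ be a blow-up along a smooth centre $\mathcal Z$, or a root stack along a smooth divisor $\mathcal Z$. Let $\mathcal E$ be the reduced preimage of $\mathcal Z$, and let $x$ be the Euler class of its normal bundle. Tubular neighbourhoods show that $\mathcal Y$ is the homotopy push-out of $\mathcal Z\leftarrow\mathcal E\to\mathcal Y'$.

The map $\mathcal E\to\mathcal Z$ is a projective bundle or a root gerbe. In both cases, the powers of $x$ generate $K^*(\mathcal E)$ over $K^*(\mathcal Z)$. All multiples of $x$ extend to $\mathcal Y'$ by the Gysin map. Thus $K^*(\mathcal Y')\oplus K^*(\mathcal Z)\to K^*(\mathcal E)$ is surjective, and the Mayer–Vietoris sequence gives
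$$\operatorname{odd}(\mathcal Y')+\operatorname{odd}(\mathcal Z)=\operatorname{odd}(\mathcal Y)+\operatorname{odd}(\mathcal E).$$
The right-hand side of the proposition satisfies the same relation, by the scissors relations. The proposition holds for $\mathcal Z$ and $\mathcal E$ by induction. Hence it holds for $\mathcal Y$ if and only if it holds for $\mathcal Y'$.

By Bergh's destackification theorem [Be2, Theorem 1.2], a sequence of such modifications turns $\mathcal Y$ into an iterated root stack, along smooth divisors, over a smooth coarse space. This space is projective, and for it the proposition holds by the definition of $\Phi$. ∎

**Proposition 3.2.** *If $\mathcal Y^A$ is even for every finite $A\subset S$, then $\Phi$ vanishes on every stratum of $\mathcal Y$.*

*Proof.* We may assume that $\mathcal Y$ is connected. By induction on the dimension, $\Phi$ vanishes on all strata other than the open stratum $\mathcal U_0$. Proposition 3.1 then gives $\varphi(\mathcal U_0)=0$.

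Let $Y$ be the coarse space, and let $\tilde Y\to Y$ be a projective resolution which is functorial for smooth morphisms [Ko, Theorem 3.36]. Take $z\in Z$ with stabiliser $A$. Extend a basis of the characters of $S/A$ from the orbit of $z$ to semi-invariant functions. This identifies an invariant affine neighbourhood of $z$ with $S\times^AZ_0$, where $Z_0$ is smooth.

Write $T_zZ_0=(T_zZ_0)^A\oplus N$. By linearisation and Luna's fundamental lemma [Lu], a Zariski neighbourhood of the image of $z$ in $Y$ has a smooth map to $N/A$, under which the stratum of $z$ is the preimage of the origin. The functorial resolution of $N/A$ is toric. So over each stratum, $\tilde Y$ is Zariski-locally trivial, with fibre a disjoint union of tori. Over $\mathcal U_0$ the fibre is a point.

It follows that $\Phi(\tilde Y)=\Phi(\mathcal U_0)$. This polynomial has non-negative coefficients and vanishes at $1$, so it is zero. ∎

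**Proposition 3.3.** *Fix $r\geq1$. Suppose that $\mathcal Y^A$ fails to be even for some finite $p$-subgroup $A\subset S$, and that every such $A$ is isomorphic to $(\mathbb Z/p)^r$. Then $\varphi(\mathcal Y)\ne0$.*

*Proof.* For a finite $p$-subgroup $B\subset S$, let $g(B)$ be the sum of $\varphi(\mathcal U)$ over the strata whose stabiliser has Sylow $p$-subgroup $B$. Proposition 3.1 gives $\operatorname{odd}(\mathcal Y^A)=\sum_{B\supset A}|B|^2g(B)$. By Möbius inversion,
$$\varphi(\mathcal Y)=\sum_Bg(B)=\sum_A\operatorname{odd}(\mathcal Y^A)\sum_{B\subset A}\mu(B,A)\,|B|^{-2}.$$
For $A\cong(\mathbb Z/p)^r$, the inner sum is $\prod_{i=0}^{r-1}(p^{-2}-p^i)$. This is non-zero and independent of $A$. ∎

## 4. Reductive groups

In this section, we carry the results above over to classifying stacks. Let $G$ be reductive. By a *Levi subgroup*, we mean the centraliser of a non-trivial torus in $G$. By a *flag space*, we mean a product $X$ of full flag varieties of representations of $G$, with an ample linearisation. If $A\subset G$ is diagonalisable, each component of $X^A$ is a flag space for $C_G(A)$.

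We recall the stratification of the unstable locus of $[X/G]$ [Ki, §§12–13]. For disconnected $G$, it is obtained from that for $G^0$ by choosing a $G$-invariant norm on cocharacters. Each connected stratum is smooth and has the form $[X_1^+/P]$, with the following notation.

- $P$ is the parabolic subgroup of a non-trivial cocharacter $\lambda$, and $L=C_G(\lambda)$.
- $X_1$ is a component of $X^\lambda$, regarded as a flag space for $L$ with a twisted linearisation.
- $X_1^+\to X_1^{ss}$ is the attracting affine space bundle.

The stratum is thus homotopy equivalent to $[X_1^{ss}/L]$, and has the same class up to a power of $\mathbb L$. Moreover, $\lambda$ acts on its normal bundle with non-zero weights.

**Lemma 4.1.** *Let $X$ be a flag space for $G$.*

(a) *If $G$ is even, then $[X^{ss}/G]$ is even.*

(b) *If $[X^{ss}/G]$ and all Levi subgroups are even, then $G$ is even.*

(c) *The class $\{X\}\{BG\}-\{[X^{ss}/G]\}$ is a $\Lambda$-linear combination of classes $\{BL\}$, with $L$ a Levi subgroup.*

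*Proof.* By the projective bundle formula, $[X/G]$ is even if and only if $G$ is. Now (a) follows from (1.1). So does (b), since the unstable strata are even by (a).

For (c), first note that $\{[X^{ss}/G]\}$ lies in the $\Lambda$-span of $\{BG\}$ and the $\{BL\}$. This is clear if $X^{ss}$ is empty. Otherwise every $X_1$ has smaller dimension than $X$, and we use induction. Applying this statement to each $[X_1^{ss}/L]$ gives (c). ∎

Suppose now that $G$ has finite centre. Choose a faithful representation $\bigoplus V_i$ such that the centre acts by scalars on each $V_i$. Let $X$ be the product of the flag varieties of the $V_i$, and let $S$ be the diagonal torus of $\prod\mathrm{GL}(V_i)$. A reductive subgroup of $G$ which fixes a point of $X$ embeds in $S$, through its action on the graded pieces of the flags.

Linearise $X$ by a generic strictly dominant character of $S$. Then every semistable point is stable. Indeed, otherwise some semistable point would be fixed by a non-trivial torus, which must act trivially on the fibre of the line bundle. A maximal torus of $G$ has finitely many stabilisers on $X$, so this confines the character to finitely many proper subspaces.

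We obtain a split stack, possibly empty,
$$\mathcal Y_G=[X^{ss}/G],$$
presented by the tautological line bundles. The centre of $G$ acts trivially on $X$, and we regard it as a subgroup of $S$.

A point fixed by a finite subgroup $A'\subset G$ is semistable for $G$ if and only if it is semistable for $C_G(A')$ [Ke, §4]. Consequently,
$$\mathcal Y_G^A=\coprod\,[X_1^{ss}/C_G(A')].\tag{4.1}$$
The union is over the conjugacy classes of pairs $(A',X_1)$, where $X_1$ is a component of $X^{A'}$ along which the embedding $A'\to S$ has image $A$.

**Definition.** A reductive group is *hereditarily even* if the centraliser of every finite abelian subgroup is even.

The centraliser of a diagonalisable subgroup is the centraliser of a finite subgroup of it. So this property passes to Levi subgroups. Elementary groups are hereditarily even by Proposition 1.4.

**Proposition 4.2.**

(a) *If $G$ is hereditarily even, then $\Phi(BG)=0$.*

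(b) *Suppose that $G$ has finite centre, and that the centralisers of all non-central finite abelian subgroups are even. If $\Phi(BG)=0$, then $G$ is even.*

*Proof.* (a) We use noetherian induction on $G$. If the centre is infinite, choose a character $\chi$ which is non-trivial on a central torus. Then $\ker\chi$ is hereditarily even by Lemma 1.3(a), and $\{B\ker\chi\}=(\mathbb L-1)\{BG\}$. If the centre is finite, then all $\mathcal Y_G^A$ are even by (4.1) and Lemma 4.1(a). Hence $\Phi(\mathcal Y_G)=0$ by Proposition 3.2. Levi subgroups are proper, so Lemma 4.1(c) completes the induction.

(b) The Levi subgroups are hereditarily even. So $\Phi(\mathcal Y_G)=0$ by (a) and Lemma 4.1(c). By (4.1), $\mathcal Y_G^A$ is even whenever $A\not\subset Z(G)$. Proposition 3.2, applied to these fixed loci, shows that $\Phi$ vanishes on all strata with stabiliser larger than $Z(G)$. Proposition 3.1 now gives
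$$\operatorname{odd}(\mathcal Y_G)=|Z(G)|_p^2\,\varphi(\mathcal Y_G)=0,$$
and Lemma 4.1(b) applies. ∎

**Proposition 4.3.** *For every $n$, the function $\Phi(\nu_n)$ is regular at $q=1$.*

*Proof.* Let $G=\mathrm{PGL}_n$. Each unstable stratum of $[X/G]$ maps to the classifying stack of a proper parabolic subgroup, so it lies in $J_{<n}$. Hence
$$\{X\}\,\nu_n=\int_{\mathcal Y_G}\eta_n.$$
By (2.1), the right-hand side is a combination of classes of fibre products of the $X_d$ over $\mathcal Y_G$, with coefficients regular at $\mathbb L=1$. These fibre products are split stacks, on which $\Phi$ is a polynomial. Finally, $\{X\}$ is a polynomial in $\mathbb L$ which does not vanish at $1$. ∎

## 5. Tori over abelian groups

For a finite set $\Omega$, put $T_\Omega=\mathbb G_m^\Omega/\mathbb G_m$. In this section, we study the groups
$$G_\Gamma=T_\Gamma\rtimes\Gamma,$$
where $\Gamma$ is an abelian $p$-group acting on itself by translation. These groups have finite centre.

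**Lemma 5.1.**

(a) *If $\Gamma=(\mathbb Z/p)^2$, the centraliser of every non-central element of $G_\Gamma$ is elementary.*

(b) *If $G_\Gamma$ is even and $|\Gamma|$ divides $m$, then $T_\Gamma[m]\rtimes\Gamma$ is even.*

(c) *If a cyclic $p$-group $C$ acts on a variety $O$ isomorphic to a torus, then $\Phi([O/C])=0$.*

*Proof.* (a) Let $H$ be the centraliser of $g$. If $g\in T_\Gamma$, then $H/T_\Gamma$ is a proper subgroup of $\Gamma$. Otherwise, $g$ and $H\cap T_\Gamma$ generate a diagonalisable normal subgroup of index at most $p$ in $H$.

(b) The homomorphism
$$T_\Gamma\times\mathbb G_m\to\mathbb G_m^\Gamma,\qquad(t,s)\mapsto s\,t^m\Big(\prod_\gamma t_\gamma\Big)^{-m/|\Gamma|},$$
is equivariant and surjective, with kernel isomorphic to $T_\Gamma[m]$. Apply Lemma 1.3 to $G_\Gamma\times\mathbb G_m$.

(c) The group $C$ acts by translations composed with group automorphisms. Embed the character lattice of $O$ in a permutation lattice $\mathbb Z^\Omega$. Lifting the action gives $[O/C]=[\mathbb G_m^\Omega/H]$, where $H$ is an extension of $C$ by $\ker(\mathbb G_m^\Omega\to O)$ acting monomially. As $H$ is elementary, Lemma 1.1 and Proposition 4.2(a) apply. ∎

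### 5.1. Rank two at the prime 2

**Proposition 5.2.** *Let $p=2$ and $\Gamma=\mathbb Z/e\times\mathbb Z/2$, with $e\in\{2,4\}$. If $\Phi(B(T_\Gamma\rtimes\Gamma'))=0$ for all proper subgroups $\Gamma'\subset\Gamma$, then $\Phi(BG_\Gamma)=0$.*

*Proof.* Let $\sigma$ and $\tau$ generate the two factors, and write elements of $T_\Gamma$ as $(t_i,t_i')_{i\in\mathbb Z/e}$. Let $G_\Gamma$ act monomially on $\mathbb A^\Gamma$, with $T_\Gamma$ acting through the characters $t_{i+1}/t_i$ and $t'_{i+1}/t'_i$.

Let $\mathbb G_m^2\subset\mathbb G_m^\Gamma$ be the subtorus fixed by $\sigma$. The group $G_\Gamma$ permutes its cosets transitively. The stabiliser of $\mathbb G_m^2$ is
$$G'=T'\rtimes\Gamma,\qquad T'=\{(c\zeta^i,c'\zeta'^i)\ :\ c,c'\in\mathbb G_m,\ \zeta,\zeta'\in\mu_e\}/\mathbb G_m .$$
So $[\mathbb G_m^\Gamma/G_\Gamma]=[\mathbb G_m^2/G']$. Apply Lemma 1.1 to both sides. Since $T'\rtimes\langle\sigma\rangle$ is elementary, it remains to show that $\Phi(BG')=0$.

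We have $G'=D\rtimes H$. Here $D$ is generated by $\sigma$ and the elements $(c,c')$, and $H\cong\mu_e\wr\mathbb Z/2$ is generated by $\tau$ and the elements $(\zeta^i,\zeta'^i)$. Fix a primitive $e$-th root of unity $\xi$, and embed $D$ in $P=\mathbb G_m^{\mathbb Z/e}$ by
$$(c,c')\sigma^a\mapsto(x_j)_j,\qquad x_j=(c/c')\,\xi^{aj}.$$
The action of $H$ extends to $P$: the subgroup $\mu_e^2$ shifts the indices, and $\tau$ acts by $x_j\mapsto x_{-j}^{-1}$.

The characters $y_j=x_{j+1}/x_j$ are permuted by $H$, and $D$ is the subgroup on which they are all equal. They therefore define a monomial action of $P\rtimes H$ on $\mathbb A^e$ for which $[\mathbb G_m^e/(P\rtimes H)]$ is a $\mathbb G_m$-torsor over $BG'$. By Lemma 1.1, $\{BG'\}$ lies in the $\Lambda$-span of the classes $\{B(P\rtimes H')\}$ with $H'\subset H$.

Finally, the characters $x_j^{\pm1}$ give an equivariant exact sequence $1\to P\to\mathbb G_m^{2e}\to\mathbb G_m^e\to1$, in which $H$ acts on the last two tori by permutations. By [Be1, §3], the class of $B(P\rtimes H')$ in $R(BH')$ is the quotient of the classes of these two quasi-split tori, and is a $\Lambda$-linear combination of classes $\{BH''\}$ with $H''\subset H'$. All these groups are elementary, so $\Phi(BH'')=0$. ∎

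**Corollary 5.3.** *Let $p=2$ and $\Gamma=(\mathbb Z/2)^2$. Then $T_\Gamma[m]\rtimes\Gamma$ is even for every power $m$ of $2$.*

*Proof.* The groups $T_\Gamma\rtimes\Gamma'$ with $\Gamma'\ne\Gamma$ are elementary, so $\Phi(BG_\Gamma)=0$. By Lemma 5.1(a) and Proposition 4.2(b), $G_\Gamma$ is even. Lemma 5.1(b) covers the case $m\ge4$. For $m=2$, the group has the abelian subgroup $\Gamma^\vee\times\Gamma$ of index $2$, so it is elementary. For $m=1$, it is abelian. ∎

### 5.2. Rank two at odd primes

**Proposition 5.4.** *If $p$ is odd and $\Gamma=(\mathbb Z/p)^2$, then $G_\Gamma$ is not even.*

*Proof.* Suppose that it is even. Then it is hereditarily even by Lemma 5.1(a), so $\Phi(BG_\Gamma)=0$. Let $U\subset\mathbb G_m^\Gamma$ be the kernel of the product map.

*Step 1: $\Phi([U/\Gamma])=0$.* Consider the cellular chain complex $\mathbb Z\Gamma\to(\mathbb Z\Gamma)^2\to\mathbb Z\Gamma$ of $\mathbb R^2/p\mathbb Z^2$. The boundaries in degree $0$ form the character lattice of $T_\Gamma$, and those in degree $1$ form the character lattice of $U$. The first homology is $\mathbb Z^2$ with trivial action. Dually, $T_\Gamma$ embeds in $\mathbb G_m^{\Gamma\sqcup\Gamma}$, and the quotient is an equivariant $\mathbb G_m^2$-torsor over $U$. Lemma 1.1 gives
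$$(q-1)^2\,\Phi([U/\Gamma])=(q^{p^2}-1)^2\,\Phi(BG_\Gamma)=0 .$$

*Step 2: compactification.* Let $X$ be a smooth projective $\Gamma$-equivariant toric compactification of $U$ [CHS]. Since $U$ has no non-zero invariant cocharacter, no non-zero cone of the fan is $\Gamma$-stable. So the boundary orbits have cyclic stabilisers in $\Gamma$, and $X^\Gamma=U^\Gamma=\mu_{p^2}$. By Lemma 5.1(c), we have $\Phi([X/\Gamma])=0$.

If $H\subset\Gamma$ has order $p$, then $[X^H/\Gamma]\cong BH\times[X^H/(\Gamma/H)]$, and $X^H$ is a disjoint union of tori permuted by $\Gamma/H$. Since $\{BH\}=1$, we also get $\Phi([X^H/\Gamma])=0$. Clearly $\Phi([X^\Gamma/\Gamma])=0$. By Proposition 3.1, the stack $[X/\Gamma]$ is even. In particular, $K^3_\Gamma(X)=0$.

*Step 3: a class in degree two.* Let $\Sigma=\bigcup_HX^H$ be the non-free locus. Each $X^H$ is smooth, and two of them meet only in $X^\Gamma$. The components of
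$$U^H=\Big\{y\in\mathbb G_m^{\Gamma/H}:\big(\textstyle\prod y\big)^p=1\Big\}$$
are distinguished by the value of $\prod y$. So two points $u,u'\in X^\Gamma$ lie in the same component of $\Sigma$ if and only if $u^p=u'^p$. Let $\Sigma_0$ be the component containing $\mu_p$.

We use ordinary cohomology with $\mathbb F_p$-coefficients. Let $a,b$ be a basis of $H^1(\Gamma)$, so that $ab,\beta a,\beta b$ is a basis of $H^2(\Gamma)$. For an equivariant class $h$ of degree $2$ and a point $u\in X^\Gamma$, let $h(u)$ be the coefficient of $ab$ in the restriction of $h$ to $u$. Let $f\in H^2_\Gamma(\Sigma)$ be equal to $ab$ on $\Sigma_0$ and to zero elsewhere.

The action outside $\Sigma$ is free, so $H^i_\Gamma(X,\Sigma)=0$ for $i>2\dim X=2p^2-2$. The Atiyah–Hirzebruch differentials for $\kappa$ have length at least $2p^2-1$. Hence $\partial f\in H^3_\Gamma(X,\Sigma)$ lifts to $\kappa^3_\Gamma(X,\Sigma)$. The theories $\kappa$ and $K$ agree in degrees $2$ and $3$. So by Step 2, this lift is the boundary of a class in $\kappa^2_\Gamma(\Sigma)$. Its image $g\in H^2_\Gamma(\Sigma)$ satisfies $\partial g=\partial f$.

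Since $g$ comes from $\kappa$, it is killed by the Milnor operation $Q_2$. But $Q_2(ab)\neq0$, whereas $Q_2\beta a=Q_2\beta b=0$. So $g(u)=0$ for all $u$. Therefore $f-g$ extends to a class $h\in H^2_\Gamma(X)$ with
$$h(u)=1\ \text{ for }u\in\mu_p,\qquad h(u)=0\ \text{ for }u\in\mu_{p^2}\setminus\mu_p.\tag{5.1}$$

*Step 4: the contradiction.* The group $H^2(X)$ is spanned by boundary divisors, so $h$ maps to zero in $H^2(U)$. Let $m$ be the multiplication of $U$. The class
$$m^*h-\mathrm{pr}_1^*h-\mathrm{pr}_2^*h+h|_1\in H^2_\Gamma(U\times U)$$
comes from $H^2_\Gamma(U\times U,U\vee U)$. The pair $(U\times U,U\vee U)$ has no cohomology below degree $2$, so this group injects into $H^2(U\times U)$. Hence the displayed class is zero, and $u\mapsto h(u)-h(1)$ is a homomorphism $\mu_{p^2}\to\mathbb F_p$. By (5.1), it takes the value $-1$ both at a generator and at its square, because $p$ is odd. This is impossible. ∎

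### 5.3. Rank three at the prime 2

The next argument uses an unramified Brauer class of the kind studied by Saltman [Sa] and Bogomolov [Bo].

**Proposition 5.5.** *If $p=2$ and $\Gamma=(\mathbb Z/2)^3$, then $G_\Gamma$ is not even.*

*Proof.* Suppose that it is even. By Lemma 5.1(b), so is $G=T_\Gamma[8]\rtimes\Gamma\subset\mathrm{PGL}_8$. Let $\tilde G$ be the preimage of $G$ in $\mathrm{SL}_8/\mu_4$. It is a central extension of $G$ by $Z=\mu_8/\mu_4$, with the following two properties.

1. *Commuting elements of $G$ have commuting lifts.* Indeed, any two elements preserve a common coordinate subspace of dimension $4$. If the commutator of their lifts to $\mathrm{SL}_8$ is a scalar, taking determinants on this subspace shows that it lies in $\mu_4$.
2. *Every character of $\tilde G$ is trivial on $Z$.* Otherwise, the preimage of $G$ in $\mathrm{GL}_8$ would have a character restricting to $t\mapsto t^4$ on scalars. But this preimage contains $\mu_8\wr\Gamma$, all of whose characters are trivial on the scalars $\mu_8$.

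The extension is classified by a map $BG\to B^2Z$. By (E3), this makes $E^{BG}$ an $E[Z^\vee]$-module. The generator of $Z^\vee$ acts as multiplication by an element of $E^0(BG)$. By property 1, every homomorphism $(\mathbb Z/2^N)^2\to G$ lifts to $\tilde G$ when $N$ is large. So this element is $1$, by (E1).

Thus $Z^\vee$ acts trivially on the homotopy groups of $E^{BG}$, which are torsion-free and lie in even degrees. The homotopy fixed point spectral sequence is then concentrated in even bidegrees, and collapses. So there is an $E[Z^\vee]$-module map $E\to E^{BG}$ sending $1$ to $1$. It follows that restriction to the base point, $E^{BG}\to E$, has a section as a map of $E^{B^2Z}$-modules.

By (E4), the corresponding map of local systems on $B^2Z$ has a section. On stalks, this map is the restriction $E^{B\tilde G}\to E^{BZ}$. Hence the Euler class of the non-trivial character of $Z$ extends to $E^2(B\tilde G)$. Taking leading terms in the Atiyah–Hirzebruch spectral sequence shows that $H^2(\tilde G,\mathbb Z)\to H^2(Z,\mathbb Z)$ is non-zero. This contradicts property 2. ∎

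## 6. Groups of monomial matrices

In this section, we prove evenness for groups built from wreath products. Both of the following lemmas depend on the height being $2$.

**Lemma 6.1.** *Let a finite group $W$ act on a finite abelian $p$-group $M$. Then $M\rtimes W$ is even if and only if $M^\vee\rtimes W$ is even.*

*Proof.* By naturality, the first equivalence in (E3) is $W$-equivariant. By (E2), it gives $E[B(M\rtimes W)]\simeq E^{B(M^\vee\rtimes W)}$. The dual of the left-hand side is $E^{B(M\rtimes W)}$. Now use (E1) and symmetry. ∎

The next lemma is a variant of Kriz's criterion, which relates evenness to permutation modules [Kr].

**Lemma 6.2.** *Let $G\to C$ be a surjection from a finite group to a cyclic $p$-group, with kernel $N$. Suppose that the preimage of every subgroup of $C$ is even. Then there are a finite $C$-set $\Sigma$ and an equivalence $E^\Sigma\simeq E^{BN}$ of $E$-modules with $C$-action.*

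*Proof.* Let $C_j\subset C$ be the subgroup of order $p^j$, and let $G_j$ be its preimage. Let $c$ be the Euler class of a faithful character $\chi$ of $C$, and put $f_j=[p^j](c)$. Then $E^0(BC_j)=E^0[[c]]/f_j$. Put $M=E^0(BG)$.

The circle bundle of $\chi^{p^j}$ over $BG$ is the mapping torus of a generator $\sigma$ of $C$ acting on $BG_j$. Comparing its Gysin and Wang sequences gives two facts.

- We have $M/f_jM\cong E^0(BG_j)^\sigma$. This is the kernel of a map of finite free modules over a regular local ring of dimension $2$. Hence it is free over $E^0$.
- Every element of $M$ killed by $f_j$ is a transfer from $G_j$.

We claim that $M/f_jM\cong\bigoplus_iE^0[[c]]/f_{e_i}$ for some integers $e_i\le j$. This is clear for $j=0$. For the induction step, put $M'=M/f_jM$, and lift the generators of such a decomposition of $M'/f_{j-1}M'$ to elements $g_i\in M'$.

If $e_i<j-1$, write $f_{e_i}g_i=f_{j-1}y$, and replace $g_i$ by $g_i-(f_{j-1}/f_{e_i})y$. Then $f_{e_i}g_i=0$, and the $g_i$ still generate $M'$ by Nakayama's lemma.

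The module $f_{j-1}M'$ is free over $E^0$, being the kernel of a surjection of free modules. It is also a module over $D=E^0[[c]]/(f_j/f_{j-1})$. This ring is finite free over $E^0$, and it is regular because $f_j/f_{j-1}\equiv p\pmod c$. So $f_{j-1}M'$ is free over $D$.

Choose a $D$-basis among its generators $f_{j-1}g_i$ with $e_i=j-1$, and raise the corresponding $e_i$ to $j$. From each remaining $g_i$ with $e_i=j-1$, subtract a combination of the chosen ones so that $f_{j-1}g_i=0$. We obtain a surjection $\bigoplus_iE^0[[c]]/f_{e_i}\to M'$ of free $E^0$-modules of equal rank. This proves the claim.

Now take $p^j=|C|$, so that $f_jM=0$. Each generator $g_i$ is the transfer of an element of $E^0(BG_{e_i})$. This element defines an equivariant map $E^{C/C_{e_i}}\simeq E[C/C_{e_i}]\to E^{BN}$. The sum of these maps is an equivalence on homotopy fixed points, so its cofibre $Q$ satisfies $Q^{hC}=0$.

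The Gysin sequence for $B\mathbb Z\to BC$ then shows that $\sigma-1$ is bijective on the finitely generated $E^*$-module $\pi_*Q$. But $\sigma-1$ is nilpotent modulo $p$. So $Q=0$ by Nakayama's lemma. ∎

**Proposition 6.3.** *Let $W$ be a Sylow $p$-subgroup of a product of symmetric groups, acting on a non-empty set $\Omega$ in the standard way. Let $\Gamma$ be a cyclic $p$-group, or let $p=2$ and $\Gamma=(\mathbb Z/2)^2$. Then $T_{\Omega\times\Gamma}\rtimes(W\wr\Gamma)$ is even.*

*Proof.* Fix a power $m$ of $p$, and put $C=\mathbb Z/m$. For a permutation group $V$ on a non-empty finite set, let $s_V\colon C\wr V\to C$ be the sum of the coordinates. Call $V$ *good* if $s_V^{-1}(C')$ is even for every subgroup $C'\subset C$. The trivial group acting on one point is good.

Suppose that $V$ is good, and let $\Sigma$ be the $C$-set given by Lemma 6.2 for $N=\ker s_V$. The surjection $C\wr(V\wr\Gamma)\to C\wr\Gamma$ has kernel $N^\Gamma$. The Künneth formula gives a $C\wr\Gamma$-equivariant equivalence
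$$E^{B(N^\Gamma)}\simeq(E^{BN})^{\otimes\Gamma}\simeq E^{\Sigma^\Gamma}.$$
Take homotopy fixed points under $H=s_\Gamma^{-1}(C')$. We see that $s_{V\wr\Gamma}^{-1}(C')$ is even as soon as the stabilisers in $H$ of all points of $\Sigma^\Gamma$ are even.

If $\Gamma$ is cyclic, these stabilisers are elementary, so $V\wr\Gamma$ is good. The same argument, with $C\times C$ in place of $C\wr\Gamma$, shows that a product of good groups is good. Now $W$ is a product of iterated wreath products of $\mathbb Z/p$. So $W$ is good, and so is $W\wr\Gamma$ for cyclic $\Gamma$.

Next let $\Gamma=(\mathbb Z/2)^2$, $V=W$ and $C'=0$. A stabiliser which does not surject onto $\Gamma$ is elementary. If it does surject, the point is a $C^\Gamma$-translate of a constant element of $\Sigma^\Gamma$. As $H$ is normal in $C\wr\Gamma$, the stabiliser is then isomorphic to $\ker(C''\wr\Gamma\to C'')$ for a subgroup $C''\subset C$, say of order $m''$. This group is $T_\Gamma[m'']^\vee\rtimes\Gamma$, which is even by Corollary 5.3 and Lemma 6.1.

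Write $T=T_{\Omega\times\Gamma}$. In all cases, we have shown that $\ker s_{W\wr\Gamma}=T[m]^\vee\rtimes(W\wr\Gamma)$ is even. By Lemma 6.1, so is $T[m]\rtimes(W\wr\Gamma)$. The colimit over $m$ of the classifying spaces of these groups maps to $B(T\rtimes(W\wr\Gamma))$ by a mod $p$ homology equivalence. Since $K$-homology commutes with this colimit, the result follows. ∎

## 7. Projective linear groups

### 7.1. Centralisers

Let $\Gamma_0=(\mathbb Z/p)^2$ for odd $p$, and let $\Gamma_0=(\mathbb Z/2)^3$ for $p=2$. Thus $|\Gamma_0|=d_p$. The group $G_{\Gamma_0}$ is the centraliser in $\mathrm{PGL}_{d_p}$ of the subgroup $\Gamma_0^\vee\subset T_{\Gamma_0}$. By Propositions 5.4 and 5.5, it is not even. We now show that it is the only such centraliser.

**Proposition 7.1.** *Suppose that $d_p\nmid n$ or that $n=d_p$. Let $G$ be the centraliser of a finite abelian subgroup $A\subset\mathrm{PGL}_n$. Then $G$ is even, unless $n=d_p$, $A\cong\Gamma_0^\vee$ and $G\cong G_{\Gamma_0}$.*

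*Proof.* We begin by describing $G$. Let $A_0$ be the radical of the commutator pairing on $A$. Denote preimages in $\mathrm{GL}_n$ by tildes. As a representation of $\tilde A$, we have
$$\mathbb C^n=\bigoplus_{i\in I}\rho_i\otimes\mathbb C^{m_i}.$$
Here $I$ is a set of characters of the centre $\tilde A_0$, and $\rho_i$ is the unique irreducible representation with central character $i$. It has dimension $|A/A_0|^{1/2}$.

Commutators define a homomorphism $G\to A^\vee$, with kernel $G^0=(\prod_i\mathrm{GL}_{m_i})/\mathbb G_m$. Let $\Gamma$ be the image of $G$ in $A_0^\vee$. Since $A$ maps onto $(A/A_0)^\vee$, the kernel of $G\to\Gamma$ is $G^0A$. The group $\Gamma$ acts freely on $I$ by translation and preserves the $m_i$. In particular, $|\Gamma|$ divides $n$.

Let $G'\subset G$ consist of the elements which map each summand $\rho_i\otimes\mathbb C^{m_i}$ to its image by a map of the form $u_i\otimes\mathrm{id}$. Then $G=G^0G'$, and $G'$ acts on $G^0$ by permuting the factors through $\Gamma$. The group $G'$ is an extension of $\Gamma$ by $T_IA$. Moreover, $T_I\cap A=A_0$, and $G'/T_I\subset A^\vee$ is abelian.

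*Case 1: the Sylow $p$-subgroup of $\Gamma$ is cyclic or isomorphic to $(\mathbb Z/2)^2$.* By the transfer, we may replace $\Gamma$ by this subgroup, and $G$ and $G'$ by its preimages. Embed $A$ in a torus $S$, and form the central product $GS=(G\times S)/A$. Then $G'S$ is an extension of $\Gamma$ by the torus $T_IS$. We claim that it splits.

Its quotient by $T_I$ is an abelian extension of $\Gamma$ by the divisible group $S/A_0$, and therefore splits. So it suffices to show that $H^2(\Gamma,T_I)\to H^2(\Gamma,T_IS)$ is zero. Since $\Gamma$ acts freely on $I$, we have
$$H^2(\Gamma,T_I)\cong H^3(\Gamma,\mathbb C^\times)\cong H^4(\Gamma,\mathbb Z).$$
The corresponding connecting map in degree zero sends $A_0\subset H^0(\Gamma,T_I)$ onto $\Gamma^\vee=H^2(\Gamma,\mathbb Z)$. As $\Gamma$ has rank at most $2$, the group $H^4(\Gamma,\mathbb Z)$ is spanned by products of classes of degree $2$. Hence $H^2(\Gamma,\mathbb Z)\otimes A_0\to H^2(\Gamma,T_I)$ is surjective. Its composite with the map to $H^2(\Gamma,T_IS)$ factors through $H^2(\Gamma,\mathbb Z)\otimes S=0$. This proves the claim.

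Thus $GS=(G^0\rtimes\Gamma)S$. By Lemma 1.3(a), it is enough to show that $G^0\rtimes\Gamma$ is even. This group is $(L\wr\Gamma)/\mathbb G_m$, where $L$ is a product of general linear groups. Let $T$ be its diagonal torus, and let $W$ be a Sylow $p$-subgroup of the Weyl group of $L$. The quotient by the subgroup $T\rtimes(W\wr\Gamma)$ has Euler characteristic prime to $p$. We conclude by Proposition 6.3 and the transfer.

*Case 2: all other $\Gamma$.* Since $|\Gamma|$ divides $n$, we must have $|\Gamma|=n=d_p$. Then the $\rho_i$ are characters of multiplicity one, and $I$ is a single $\Gamma$-orbit. The ratios of the elements of $I$ generate $A^\vee$. So $A=\Gamma^\vee$ and $G=G_\Gamma$.

Apart from $\Gamma_0$, the only possibility is $p=2$ and $\Gamma=\mathbb Z/4\times\mathbb Z/2$. The centraliser in $G_\Gamma$ of a non-central finite abelian subgroup $A'$ is the centraliser of $AA'$ in $\mathrm{PGL}_8$. As $|AA'|>8$, it falls under Case 1 and is even. So the Levi subgroups of $G_\Gamma$ are hereditarily even. They include $T_\Gamma\rtimes\Gamma'$ for each proper subgroup $\Gamma'$, since this is the centraliser of $T_{\Gamma/\Gamma'}$. Propositions 4.2(a) and 5.2 give $\Phi(BG_\Gamma)=0$, and Proposition 4.2(b) shows that $G_\Gamma$ is even. ∎

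### 7.2. Proofs of the main theorems

*Proof of Theorem B.* If $d_p\nmid n$, then $\mathrm{PGL}_n$ is hereditarily even by Proposition 7.1. So $\Phi(B\mathrm{PGL}_n)=0$ by Proposition 4.2(a). By Proposition 2.2 and induction, we get
$$\Phi(\nu_d)=0\qquad\text{whenever }d_p\nmid d.\tag{7.1}$$

Next let $G=\mathrm{PGL}_{d_p}$. By Proposition 7.1, every centraliser of a finite abelian subgroup of $G$ which has infinite centre is even. So all Levi subgroups of $G$ and of $G_{\Gamma_0}$ are hereditarily even.

By (4.1), Lemma 4.1(a) and Proposition 7.1, the stack $\mathcal Y_G^A$ is even unless $A\cong\Gamma_0^\vee$. Now let $X_1$ be any component of the fixed locus of $\Gamma_0^\vee$ in $X$. The group $G_{\Gamma_0}$ is not even, while its Levi subgroups are. By Lemma 4.1(b), the stack $[X_1^{ss}/G_{\Gamma_0}]$ is therefore not even. It occurs in (4.1) for some $A\cong\Gamma_0^\vee$. Proposition 3.3 now gives $\varphi(\mathcal Y_G)\neq0$.

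By Lemma 4.1(c) and Proposition 4.2(a), we have $\Phi(\{X\}\{BG\})=\Phi(\mathcal Y_G)$. By Proposition 2.2 and (7.1), we have $\Phi(BG)=\Phi(\nu_{d_p})$. Hence
$$\varphi(\nu_{d_p})\neq0.\tag{7.2}$$

Finally, let $n$ be any multiple of $d_p$. Proposition 2.2 and (7.1) give
$$\Phi(B\mathrm{PGL}_n)=\sum_{d_p\mid d\mid n}\frac{q^{d^2}-1}{g_{n/d}(q^{d^2})}\,\Phi(\nu_d).$$
The coefficient of $\Phi(\nu_d)$ has order $1-n/d$ at $q=1$, and $\Phi(\nu_d)$ is regular there by Proposition 4.3. By (7.2), the term with $d=d_p$ has order exactly $1-n/d_p$. Every other term has strictly larger order, and the theorem follows. ∎

*Proof of Theorem A.* Suppose that $f\cdot\{B\mathrm{PGL}_n\}\in\mathbb Z[\mathbb L]$ with $f\ne0$. This identity follows from finitely many relations among finitely many stacks. So it holds over a finitely generated subfield of $k$, and hence over $\mathbb C$. Choose $p$ with $d_p\mid n$. Applying $\Phi_p$ gives $f(q)\,\Phi_p(B\mathrm{PGL}_n)=0$, which contradicts Theorem B. The first assertion is the case $f=\{\mathrm{PGL}_n\}$. ∎

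*Remark.* For a variety $X$, the degree of $\Phi(X)$ is at most $\dim X$. So $\Phi$ extends to the dimensional completion of $\mathrm K_0(\mathrm{Var}_{\mathbb C})[\mathbb L^{-1}]$, with values in $\mathbb Z((q^{-1}))$. Over $\mathbb C$, Theorem A therefore holds in this completion as well.
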